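\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Nf}{\mathfrak{N}}
\newcommand{\cj}{\overline}
\newcommand{\ft}{\widehat}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Density of smooth solutions of the cubic NLS below $L^2$]
{Density of smooth solutions of the periodic cubic NLS below $L^2$ in higher dimensions}
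\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every flat torus of dimension $d\ge2$, and for every $s<0$, the smooth solutions of the cubic nonlinear Schr\"odinger equation (NLS) are dense in $C([-T,T];H^s)$. For a Baire generic datum in $H^s$, the solutions with mollified data accumulate at every continuous path issuing from that datum. The same holds for the Wick ordered equation. The proof starts from the fast rotation by the mass, which Guo and Oh used to prove non-existence on the circle. We construct states that escape this rotation and steer them by means of high frequency waves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The cubic nonlinear Schr\"odinger equation on $\T^d$}

The subject of this paper is the cubic nonlinear Schr\"odinger equation (NLS) on $\T^d=(\R/2\pi\Z)^d$:
\begin{equation}\label{NLS0}
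i\dt u+\Delta_Q u=\s|u|^2u,\qquad (t,x)\in\R\times\T^d .
\end{equation}
Here $\s=\pm1$, and $\Delta_Q=\sum Q_{jk}\partial_j\partial_k$ for an invertible real symmetric matrix $Q$. The identity matrix gives the square torus. Positive definite matrices give all flat tori, and indefinite ones give the hyperbolic NLS.

Two symmetries single out two regularities: scaling points to $s_c=\frac d2-1$, and the Galilean symmetry to $s=0$. For positive definite $Q$, the equation is locally well-posed in $H^s$ when $s>\max(s_c,0)$ \cite{BO93,BD}. When $s<0$, the cubic term has no meaning for a general path in $H^s$, and the usual substitute for a solution is a limit of smooth solutions. We therefore set
\[
\mathcal S^s_T=\text{the closure in }C([-T,T];H^s(\T^d))\text{ of the set of smooth solutions.}
\]

On the circle this set is small. Guo and Oh \cite{GO} proved that for $d=1$ and $-\frac18<s<0$, no solution with datum in $H^s\setminus L^2$ is a limit of smooth solutions. Their argument does not use the equation for the limit, so it shows that no path in $\mathcal S^s_T$ starts outside $L^2$. It strengthened the discontinuity results of Christ-Colliander-Tao \cite{CCT} and Molinet \cite{Mo}.

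For $d\ge2$ and $s<0$, the known results are of a different kind. Carles-Dumas-Sparber \cite{CDS} proved instability. Norm inflation was obtained by Carles-Kappeler \cite{CK}, with an infinite loss of regularity, by Kishimoto \cite{Ki}, and at every datum by Oh \cite{Oh}; see also \cite{SW} for the hyperbolic equation. These works exhibit approximating sequences that behave badly, but they do not describe the sequences that converge. In particular, they leave two questions open. Does non-existence in the sense of \cite{GO} persist in higher dimensions? If limits exist, what constraints do they satisfy? We answer both by determining $\mathcal S^s_T$.

\begin{theorem}[Density of smooth solutions]\label{THM:1}
Let $d\ge2$, $s<0$, and $T>0$. Then
\[
\mathcal S^s_T=C([-T,T];H^s(\T^d)).
\]
More precisely, every $w\in C([-T,T];H^s(\T^d))$ is the limit in this space of a sequence of smooth solutions of \eqref{NLS0} on $[-T,T]$ whose initial data are trigonometric polynomials.
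\end{theorem}

The range of $s$ is optimal, since for $s\ge0$ every path in $\mathcal S^s_T$ has constant $L^2$-norm. By \cite{GO}, the theorem fails for $d=1$ and $-\frac18<s<0$.

Theorem \ref{THM:1} implies that, for every $t\neq0$, the graph of the time-$t$ map of \eqref{NLS0} is dense in $H^s\times H^s$. Taking $w(t)=u_0+Rt$ with a large constant $R$, we recover norm inflation at every datum $u_0$. It occurs in the zeroth Fourier coefficient, hence with an infinite loss of regularity.

The theorem may also be compared with Christ's work \cite{Ch}, where non-uniqueness is proved for a generalized notion of weak solution. Those solutions are built from solutions of forced equations. Our approximating functions are smooth and solve the equation exactly.

One may hope that a fixed regularization of the datum selects a limit. This happens for Gaussian random data after renormalization; see \cite{BO96,DNY}, and \cite{WN} for white noise on the circle. In the opposite direction, Sun-Tzvetkov \cite{ST} and Camps-Gassot \cite{CG} found dense $G_\delta$ sets of supercritical data for which the regularized solutions are unbounded. Our second result determines all the accumulation points.

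Fix a bounded, rapidly decaying function $\chi$ on $\R^d$ that is continuous at the origin, with $\chi(0)=1$. Define $\pi_N$ by $\ft{\pi_Nf}(n)=\chi(n/N)\ft f(n)$. This covers mollification and sharp frequency cutoffs.

\begin{theorem}[Generic data]\label{THM:2}
Let $d\ge2$ and $s<0$. There is a dense $G_\delta$ set $\mathcal G\subset H^s(\T^d)$ with the following property. Let $u_0\in\mathcal G$, $T>0$, and $w\in C([-T,T];H^s(\T^d))$ with $w(0)=u_0$. Then there are integers $N_j\to\infty$ such that the solutions of \eqref{NLS0} with data $\pi_{N_j}u_0$ are smooth on $[-T,T]$ and converge to $w$ in $C([-T,T];H^s(\T^d))$.
\end{theorem}

For $u_0\in\mathcal G$, even the moduli of the Fourier coefficients of the regularized solutions fail to converge. Hence no renormalization by phase factors can produce a limit.

\subsection{The Wick ordered cubic NLS and the rotation by the mass}

For $\gamma\in\R$, consider
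\begin{equation}\label{NLS1}
i\dt u+\Delta_Qu=\s\Big(|u|^2-\gamma\fint|u|^2dx\Big)u ,
\end{equation}
where $\fint$ is the average over $\T^d$. The case $\gamma=0$ is \eqref{NLS0}, and $\gamma=2$ is the Wick ordered cubic NLS. If $u^{\rm W}$ is a smooth solution of the Wick ordered equation with mass $M=\fint|u^{\rm W}|^2dx$, then
\begin{equation}\label{gauge}
u(t)=e^{-i\nu t}u^{\rm W}(t),\qquad \nu=\s(2-\gamma)M,
\end{equation}
solves \eqref{NLS1}.

The argument of Guo and Oh rests on this formula. They prove compactness in the Wick gauge. When $M\to\infty$ and $\gamma\ne2$, the Riemann-Lebesgue lemma then forces $u$ to tend weakly to zero. This mechanism is present in every dimension, and it is the main obstacle to Theorem \ref{THM:1}, because the approximation of a general path requires $M\to\infty$.

Let $\A$ be the Wiener algebra of functions on $\T^d$ with absolutely summable Fourier coefficients. Most of the paper is devoted to the following statement.

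\begin{theorem}\label{THM:3}
Let $d\ge2$, $\gamma\in\R$, $T>0$, and
\[
w(t,x)=\sum_{k\in S}w_k(t)e^{ik\cdot x},
\]
where $S\subset\Z^d$ is finite and $w_k\in C^\infty([-T,T])$. For every $\eta>0$ there is $C_*>0$ with the following property. For every $N\ge1$, there is a smooth solution $u$ of \eqref{NLS1} on $[-T,T]$ of the form
\[
u=w+u^{\rm hi}+u^{\rm err},
\]
where
\begin{itemize}
\item[(i)] $u^{\rm hi}(t)$ is a trigonometric polynomial with frequencies in $\{|n|\ge N\}$, and $\|u^{\rm hi}(t)\|_\A\le C_*$ for $|t|\le T$;
\item[(ii)] $u^{\rm err}(0)=0$, and $\|u^{\rm err}(t)\|_\A\le\eta$ for $|t|\le T$.
\end{itemize}
\end{theorem}

We deduce Theorems \ref{THM:1} and \ref{THM:2} for \eqref{NLS1} with any $\gamma$. They therefore hold for the Wick ordered equation too.

As in \cite{GO}, we work in the Wick gauge and treat the rotation \eqref{gauge} explicitly. In this gauge, high frequency modes in general position have no effect on the low modes. When $d\ge2$, we can place them so that a prescribed finite list of four-wave interactions survives and all other interactions involving them oscillate away. The equation then reduces to a system that we call a \emph{network}. We design a network with two kinds of components.

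\smallskip
\noindent$\bullet$ \emph{Sources.} Many small triples of high modes act on a low mode as an external force. We give this force an arbitrary real frequency, so that $T$ is not limited by the period of the linear flow. The total mass of the sources is large. Thus, on their own, they would be defeated by \eqref{gauge}.

\smallskip
\noindent$\bullet$ \emph{Dark cells.} Two very large high modes couple a low mode to one more high mode. We tune the coupling so that one linear combination of the latter two modes does not rotate at all, although the large modes themselves contribute to $M$. The orthogonal combination rotates at a speed comparable to $M$, and the mechanism of \cite{GO} suppresses it. The surviving combination obeys an equation that does not involve $M$, and the sources steer it.

\smallskip
Several ingredients have precedents. The reduction to a network is weakly nonlinear geometric optics in the Wiener algebra, as in \cite{CDS}. The design of frequency sets with prescribed rectangles is in the spirit of Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT}. High modes are used to produce an effective force in \cite{Ch} and, with external controls, by Sarychev \cite{Sa}. The use of a high mode to adjust the phase goes back to \cite{CCT,Mo}. The non-rotating combination is modelled on the dark states of quantum optics \cite{Ar}.

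\begin{remark}
Theorem \ref{THM:3} gives density in $C([-T,T];X)$ for every Banach space $X$ of distributions in which trigonometric polynomials are dense and $\|e^{in\cdot x}\|_X\to0$ as $|n|\to\infty$. Examples are $W^{s,p}$ with $s<0$ and $1<p<\infty$, and Fourier weighted $L^2$-spaces whose weight tends to zero arbitrarily slowly.
\end{remark}

\begin{remark}
We do not claim that the limiting paths solve the equation in the sense of distributions. The point is that being a limit of smooth solutions imposes no condition. The case $d=1$, $s\le-\frac18$ is not addressed here.
\end{remark}

Section \ref{SEC:2} fixes notations. Networks are defined in Section \ref{SEC:3} and approximated by smooth solutions in Section \ref{SEC:4}. In Section \ref{SEC:5} we build the network that follows a given path. Theorems \ref{THM:3} and \ref{THM:1} are proved in Section \ref{SEC:6}, and Theorem \ref{THM:2} in Section \ref{SEC:7}.

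\section{Notations}\label{SEC:2}

From now on $d\ge2$, and $Q$, $\s$, $\gamma$ are fixed. We put $C_TX=C([-T,T];X)$ and $\|f\|_\A=\sum_n|\ft f(n)|$, and we identify a function with its sequence of Fourier coefficients. The Wick ordered nonlinearity is
\[
\Nf(f)=\Big(|f|^2-2\fint|f|^2dx\Big)f .
\]
It is Lipschitz on bounded subsets of $\A$.

We write $Q(n,m)=n\cdot Qm$ and $Q(n)=Q(n,n)$. Then $e^{it\Delta_Q}e^{in\cdot x}=e^{i(n\cdot x-Q(n)t)}$. The phase function is
\begin{equation}\label{Phi}
\begin{split}
\Phi(n_1,n_2,n_3)&=Q(n_1)-Q(n_2)+Q(n_3)-Q(n_1-n_2+n_3)\\
&=-2Q(n_1-n_2,\,n_3-n_2).
\end{split}
\end{equation}
We call $Q$ \emph{rational} if $Q=qQ_0$ with $q\in\R$ and an integer matrix $Q_0$. In that case we set $\tau=2|q\det Q_0|$. Otherwise we set $\tau=1$.

Since $\A$ is an algebra on which $e^{it\Delta_Q}$ acts isometrically, \eqref{NLS1} is locally well-posed in $\A$. The data whose solutions exist on $[-T,T]$ form an open subset of $\A$, on which the solution map into $C_T\A$ is continuous. A solution in $C_T\A$ with smooth datum is smooth, by Gronwall's inequality and the estimate $\||u|^2u\|_{H^m}\le C_m\|u\|_{L^\infty}^2\|u\|_{H^m}$. The same statements hold for
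\begin{equation}\label{NLS2}
i\dt u+\Delta_Qu=\s(|u|^2-2M)u,
\end{equation}
where $M\ge0$ is a constant. We record a standard perturbation lemma.

\begin{lemma}\label{LEM:stab}
Given $B,M,T$, there are $\eps_0,C>0$ with the following property. Let $\phi\in\A$, $\|u^\flat\|_{C_T\A}\le B$, and
\[
\Big\|u^\flat-e^{it\Delta_Q}\phi+i\s\int_0^te^{i(t-t')\Delta_Q}(|u^\flat|^2-2M)u^\flat\,dt'\Big\|_{C_T\A}\le\eps\le\eps_0 .
\]
Then the solution $u$ of \eqref{NLS2} with datum $\phi$ exists on $[-T,T]$, and $\|u-u^\flat\|_{C_T\A}\le C\eps$.
\end{lemma}

\begin{proof}
As long as $\|u-u^\flat\|_\A\le1$, we have
\[
\|(u-u^\flat)(t)\|_\A\le\eps+\big(3(B+1)^2+2M\big)\Big|\int_0^t\|u-u^\flat\|_\A\,dt'\Big| .
\]
Gronwall's inequality and a continuity argument give the claim.
\end{proof}

\section{Networks and their basic properties}\label{SEC:3}

We call the points of $\Z^d$ \emph{low nodes}. To \emph{attach a cell} $(o,a,b,c;\theta)$ is to choose an existing node $o$, called the base, and a number $\theta\in\tau\Z$, and to add three new abstract nodes $a,b,c$. A \emph{network} is obtained from $\Z^d$ by attaching finitely many cells, one after another. The added nodes are called \emph{high} and form a finite set $\HH$. We put $\I=\Z^d\cup\HH$.

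The \emph{network system} for $z(t)\in\ell^1(\I)$ is
\begin{equation}\label{net}
i\dot z_\ell=\s\big(L_\ell-|z_\ell|^2z_\ell+C_\ell\big),\qquad \ell\in\I .
\end{equation}
Here $L_\ell=0$ for $\ell\in\HH$, while for $k\in\Z^d$,
\[
L_k=\sum_{\substack{k_1-k_2+k_3=k\\k_2\ne k_1,k_3}}e^{-i\Phi(k_1,k_2,k_3)t}z_{k_1}\cj{z_{k_2}}z_{k_3}.
\]
The term $C_\ell$ is the sum of the contributions of the cells containing $\ell$. The cell $(o,a,b,c;\theta)$ contributes
\begin{equation}\label{cell}
\begin{aligned}
&2e^{-i\theta t}z_a\cj{z_b}z_c\quad\text{to }C_o,\qquad
&&2e^{i\theta t}z_o\cj{z_c}z_b\quad\text{to }C_a,\\
&2e^{-i\theta t}z_a\cj{z_o}z_c\quad\text{to }C_b,
&&2e^{i\theta t}z_o\cj{z_a}z_b\quad\text{to }C_c .
\end{aligned}
\end{equation}

\begin{lemma}\label{LEM:net}
The system \eqref{net} is locally well-posed in $\ell^1(\I)$, and its solutions are $C^1$ in time. The mass $M=\sum_{\ell\in\I}|z_\ell|^2$ is conserved. A solution can be continued as long as $\sum_{k\in\Z^d}|z_k|$ stays bounded.
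\end{lemma}

\begin{proof}
The right-hand side of \eqref{net} is continuous in $t$ and locally Lipschitz on $\ell^1$, uniformly in $t$. The sum $\sum_k\cj{z_k}L_k$ is real by symmetry. For a cell, put
\begin{equation}\label{Y}
Y=e^{i\theta t}z_o\cj{z_a}z_b\cj{z_c}.
\end{equation}
Its contributions to $\cj{z_\ell}C_\ell$ for $\ell=o,a,b,c$ are $2\cj Y$, $2Y$, $2\cj Y$, $2Y$, and their sum is real. Hence $M$ is conserved. This bounds the finitely many high amplitudes.
\end{proof}

A \emph{placement} is a map $\ell\mapsto n_\ell$ from $\I$ to $\Z^d$ such that $n_k=k$ for all low nodes and $n_a-n_b+n_c=n_o$ for every cell. The \emph{phase} of a triple of nodes $(\ell_1,\ell_2,\ell_3)$ is $\Phi(n_{\ell_1},n_{\ell_2},n_{\ell_3})$.

The triple is \emph{trivial} if $\ell_2\in\{\ell_1,\ell_3\}$. The \emph{corners} of a cell are the triples
\[
(a,b,c),\qquad(o,c,b),\qquad(a,o,c),\qquad(o,a,b)
\]
and their reversals. If $(a,b,c)$ has phase $\theta'$, then by \eqref{Phi} these four triples have phases $\theta',-\theta',\theta',-\theta'$. Their output frequencies $n_{\ell_1}-n_{\ell_2}+n_{\ell_3}$ are $n_o,n_a,n_b,n_c$. Thus they match the four terms in \eqref{cell}.

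A triple is \emph{spurious} if it is neither trivial nor a corner, and it contains a high node. In particular, if $\ell\ne\ell'$ are not both low, then $(\ell,\ell',\ell)$ is spurious, with phase $-2Q(n_\ell-n_{\ell'})$.

\section{Approximation of networks by smooth solutions}\label{SEC:4}

The next lemma is the only place where $d\ge2$ is used. Its proof is given at the end of the section.

\begin{lemma}\label{LEM:place}
Every network has a sequence of placements $n^{(j)}$ such that, as $j\to\infty$,
\begin{itemize}
\item[(i)] for each cell $(o,a,b,c;\theta)$, the phase of $(a,b,c)$ tends to $\theta$;
\item[(ii)] for each spurious triple, the modulus of the phase tends to infinity.
\end{itemize}
\end{lemma}

By (ii), $|n^{(j)}_\ell-n^{(j)}_{\ell'}|\to\infty$ whenever $\ell\ne\ell'$ are not both low. In particular, the high nodes tend to infinity.

\begin{proposition}\label{PROP:approx}
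Let $z\in C_T\ell^1(\I)$ solve \eqref{net}, with $z(0)$ finitely supported and with mass $M$. With $n=n^{(j)}$ as in Lemma \ref{LEM:place}, set
\[
u_j^\flat(t,x)=\sum_{\ell\in\I}z_\ell(t)\,e^{i(n_\ell\cdot x-Q(n_\ell)t)} .
\]
Then, for large $j$, the Wick ordered cubic NLS has a smooth solution $u_j$ on $[-T,T]$ with datum $u_j^\flat(0)$ and mass $M$, and $\|u_j-u_j^\flat\|_{C_T\A}\to0$.
\end{proposition}

\begin{proof}
We have $\|u_j^\flat\|_{C_T\A}\le\|z\|_{C_T\ell^1}$ for all $j$, and
\[
e^{-it\Delta_Q}\big(|u_j^\flat|^2u_j^\flat\big)
=\sum_{\ell_1,\ell_2,\ell_3\in\I}e^{-i\Phi t}z_{\ell_1}\cj{z_{\ell_2}}z_{\ell_3}\,e^{i(n_{\ell_1}-n_{\ell_2}+n_{\ell_3})\cdot x},
\]
where $\Phi$ is the phase of the triple. By Lemma \ref{LEM:net}, the trivial triples add up to
\[
\sum_{\ell\in\I}(2M-|z_\ell|^2)z_\ell\, e^{in_\ell\cdot x}.
\]
The non-trivial triples of low nodes give the terms $L_k$. The corners give the terms $C_\ell$, up to an error that tends to zero in $C_T\A$ by Lemma \ref{LEM:place}\,(i). Hence, by \eqref{net}, the quantity in Lemma \ref{LEM:stab}, with $\phi=u^\flat_j(0)$, is at most
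\[
o(1)+\sum_{\rm spurious}\ \sup_{|t|\le T}\Big|\int_0^te^{-i\Phi t'}z_{\ell_1}\cj{z_{\ell_2}}z_{\ell_3}\,dt'\Big| .
\]
Each term of the sum tends to zero, by Lemma \ref{LEM:place}\,(ii) and an integration by parts. It is also bounded by $\int_{-T}^T|z_{\ell_1}z_{\ell_2}z_{\ell_3}|\,dt$, which is summable and independent of $j$. So the sum tends to zero.

Lemma \ref{LEM:stab} now gives solutions $u_j$ of \eqref{NLS2} with $\|u_j-u_j^\flat\|_{C_T\A}\to0$. They are smooth, since their data are trigonometric polynomials. For large $j$, the nodes in the support of $z(0)$ have distinct positions, so $u_j$ has mass $M$. Thus $u_j$ solves the Wick ordered equation.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LEM:place}]
Let $j$ be so large that $B_j=\{k\in\Z^d:|k|\le j\}$ contains all low nodes that are bases of cells. It suffices to find a placement with two properties: the phase of $(a,b,c)$ is within $1/j$ of $\theta$ for each cell, and $|\Phi|\ge j$ for each spurious triple of nodes in $B_j\cup\HH$.

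We place the cells in the order in which they were attached. Let $(o,a,b,c;\theta)$ be the next one. Call the nodes of $B_j$ and the high nodes already placed \emph{old}, and let $F$ be the set of their positions. These positions are distinct, by the inductive hypothesis for the triples $(\ell,\ell',\ell)$. Since $\Phi$ is translation invariant, we may assume during this step that $n_o=0$. Put $\mathcal D=(F-F)\setminus\{0\}$. We look for $p,r\in\Z^d$ and set
\[
n_a=p,\qquad n_c=r,\qquad n_b=p+r .
\]
The phase of $(a,b,c)$ is then $-2Q(p,r)$.

\medskip
\noindent$\bullet$ {\bf Step 1:} Choice of $r$.
Let $\Lambda=j+|\theta|+1+\max_{f,f'\in\mathcal D}|Q(f,f')|$. We claim that there is $r\in\Z^d$, parallel to no element of $\mathcal D$, such that
\begin{equation}\label{r1}
\min_{f\in\mathcal D}|Q(r,f)|\ge\Lambda,\qquad |Q(r)|\ge\Lambda+2\max_{f\in\mathcal D}|Q(r,f)|,
\end{equation}
and such that $-\theta/2$ lies in the closure of the group $G_r=\{Q(p,r):p\in\Z^d\}$.

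Choose a primitive $r_0\in\Z^d$, parallel to no element of $\mathcal D$, with $Q(r_0)\ne0$ and $Q(r_0,f)\ne0$ for all $f\in\mathcal D$. This only requires avoiding finitely many proper algebraic cones. For any fixed $r_1\in\Z^d$ and all large integers $R$, the vector $r=Rr_0+r_1$ satisfies \eqref{r1} and is parallel to no element of $\mathcal D$. It remains to arrange the condition on $G_r$.

Suppose that $Q=qQ_0$ is rational. Take $r_1$ such that $r_0,r_1$ are part of a basis of $\Z^d$. Then $r$ is primitive. Applying the adjugate of $Q_0$ to $Q_0r$, we see that the greatest common divisor of the entries of $Q_0r$ divides $\det Q_0$. Hence $G_r\supset\frac\tau2\Z$, which contains $-\theta/2$.

Suppose that $Q$ is not rational, and take $r_1=0$. Write $Q=\sum_m\xi_mQ_m$, with non-zero matrices $Q_m$ having rational entries and with real numbers $\xi_m$ that are linearly independent over the rationals. If $G_r$ is not dense in $\R$, then $Qr_0$ is a real multiple of an integer vector, so the hyperplane orthogonal to it is spanned by rational vectors. Each of these is orthogonal to $Q_1r_0$, by the independence of the $\xi_m$. Thus $r_0$ is an eigenvector of $Q^{-1}Q_1$. This matrix is not scalar, because $Q$ is not rational, so its eigenvectors lie in a proper algebraic cone. We choose $r_0$ outside this cone as well. Then $G_r$ is dense, and the claim follows.

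\medskip
\noindent$\bullet$ {\bf Step 2:} Choice of $p$.
Consider the hyperplane $\{e\in\R^d:Q(e,r)=0\}$. The form $Q$ is non-degenerate on it, since $Q(r)\neq0$. No form $Q(\cdot,f)$ with $f\in\mathcal D$ vanishes identically on it, since $f$ is not parallel to $r$. Hence we can fix $e\in\R^d$ with
\[
Q(e,r)=0,\qquad Q(e)\ne0,\qquad Q(e,f)\ne0\quad\text{for all }f\in\mathcal D .
\]
For $L>0$, let $p'$ be a lattice point nearest to $Le$. The number $-\theta/2-Q(p',r)$ lies in a compact subset of $\cj{G_r}$ that does not depend on $L$. This subset is covered by finitely many intervals of radius $1/(2j)$ centered in $G_r$. Adding to $p'$ an element of a fixed finite subset of $\Z^d$, we therefore obtain $p\in\Z^d$ with
\begin{equation}\label{p1}
p=Le+O(1)\quad\text{as }L\to\infty,\qquad |2Q(p,r)+\theta|\le1/j .
\end{equation}

\medskip
\noindent$\bullet$ {\bf Step 3:} Spurious triples.
Let $(\ell_1,\ell_2,\ell_3)$ be a non-trivial triple of old and new nodes that contains at least one of $a,b,c$. Inserting the positions, we write
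\[
X_m:=n_{\ell_m}-n_{\ell_2}=\mu_mp+\rho_mr+f_m,\qquad m=1,3,
\]
with $\mu_m,\rho_m\in\{0,\pm1\}$ and $f_m\in\mathcal D\cup\{0\}$. We have $\mu_m=\rho_m=0$ only if $\ell_m$ and $\ell_2$ are both old, and then $f_m\ne0$. We show that $|Q(X_1,X_3)|\ge j$ for large $L$, unless the triple is a corner of the new cell. Up to exchanging the indices $1$ and $3$, there are four cases.

\smallskip
\noindent$\circ$ Case (a): $\mu_1\mu_3\ne0$. Then $Q(X_1,X_3)=\pm L^2Q(e)+O(L)$.

\smallskip
\noindent$\circ$ Case (b): $\mu_1\ne0$, $\mu_3=0$, $f_3\ne0$. By \eqref{p1}, $Q(X_1,X_3)=\pm LQ(e,f_3)+O(1)$.

\smallskip
\noindent$\circ$ Case (c): $\mu_1\ne0$, $\mu_3=0$, $f_3=0$. Then $\rho_3=\pm1$ and
\[
|Q(X_1,X_3)|=|\mu_1Q(p,r)+\rho_1Q(r)+Q(f_1,r)| .
\]
Since $|Q(p,r)|\le|\theta|+1$, \eqref{r1} shows that this is at least $j$, unless $\rho_1=0$ and $f_1=0$. In the exceptional case, $\{\ell_1,\ell_2\}$ is $\{o,a\}$ or $\{b,c\}$, and $\{\ell_2,\ell_3\}$ is $\{o,c\}$ or $\{a,b\}$. The triple is then a corner.

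\smallskip
\noindent$\circ$ Case (d): $\mu_1=\mu_3=0$. We may assume that $\rho_1\ne0$. If $\rho_3\ne0$, the second inequality in \eqref{r1} gives the bound. If $\rho_3=0$, then $f_3\ne0$, and the first inequality gives it.

\smallskip
There are finitely many triples, so one large $L$ works for all of them. This closes the induction.
\end{proof}

\section{Steering the low modes}\label{SEC:5}

Let $z$ solve \eqref{net} with mass $M$, and let $\nu=\s(2-\gamma)M$. We undo the gauge and the linear flow on the low nodes by setting
\begin{equation}\label{v}
v_k(t)=e^{-i(\nu+Q(k))t}z_k(t),\qquad k\in\Z^d .
\end{equation}
Then
\begin{equation}\label{veq}
i\dot v_k=(\nu+Q(k))v_k+\s\Nf(v)_k+\sum_{\text{cells based at }k}2\s e^{-i(\nu+Q(k)+\theta)t}z_a\cj{z_b}z_c .
\end{equation}
The goal of this section is the following proposition.

\begin{proposition}\label{PROP:steer}
Let $w$ be as in Theorem \ref{THM:3}, and let $0<\eta\le\frac12$. There are a network and a solution $z\in C_T\ell^1(\I)$ of \eqref{net}, with $z(0)$ finitely supported, such that $v(0)=w(0)$ and $\|v-w\|_{C_T\A}\le\eta$.
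\end{proposition}

We first study the two components. In both lemmata, $z$ is a solution of \eqref{net} on an interval $J$ with $0\in J\subset[-T,T]$, and no further cells are attached to the high nodes under discussion.

A \emph{source} at $k\in\Z^d$ with parameters $\alpha>0$, $\beta\in\C$, $\omega\in\R$ consists of two cells $(k,a,b,c;\theta)$ and $(a,a',b',c';0)$, with initial values
\[
z_a=z_{c'}=\alpha\beta,\qquad z_b=z_c=\alpha,\qquad z_{a'}=\sqrt{|\omega|/2},\qquad z_{b'}=\s\sgn(\omega)\sqrt{|\omega|/2}.
\]

\begin{lemma}[Sources]\label{LEM:source}
Suppose that $|z_k|\le B$ on $J$. If $\alpha$ is small enough, then
\[
z_a\cj{z_b}z_c=\alpha^3\beta e^{-i\omega t}+O(\alpha^4)\quad\text{on }J.
\]
The threshold for $\alpha$ and the implicit constant depend only on $\beta,\omega,B,T$. In particular, they do not depend on $\theta$.
\end{lemma}

\begin{proof}
Work on the largest subinterval containing $0$ on which $z_a,z_b,z_c,z_{c'}$ are bounded by $(|\beta|+2)\alpha$, and $z_{a'},z_{b'}$ are bounded by $|\omega|^{1/2}+1$. By \eqref{cell}, $\dot z_b$ and $\dot z_c$ are $O(\alpha^2)$. Hence $z_b,z_c=\alpha+O(\alpha^2)$.

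For $\ell=a',b'$ we have $i\dot z_\ell=-\s|z_\ell|^2z_\ell+O(\alpha^2)$, and so
\[
z_\ell(t)=z_\ell(0)e^{i\s|\omega|t/2}+O(\alpha^2).
\]
This gives $2\s z_{a'}\cj{z_{b'}}=\omega+O(\alpha^2)$. The two remaining equations then read
\[
i\dot z_a=\omega z_{c'}+O(\alpha^2),\qquad i\dot z_{c'}=\omega z_a+O(\alpha^2).
\]
Taking their sum and difference, we find $z_a,z_{c'}=\alpha\beta e^{-i\omega t}+O(\alpha^2)$. For small $\alpha$, these estimates strictly improve the assumed bounds, so they hold on all of $J$.
\end{proof}

Next, let $\ld\in\R\setminus\{0\}$ and $y_0\in\C$, and let $g>0$ be large. A \emph{dark cell} at $k\in\Z^d$ is a cell $(k,a,b,c;\theta)$, where $\theta\in\tau\Z$ is chosen so that
\begin{equation}\label{kappa}
\kappa:=\nu+Q(k)+\theta-\s g/\ld\in[0,\tau).
\end{equation}
With $D_0=-\s\kappa-2|y_0|^2$, its initial values are
\[
z_a=\sqrt{(g-D_0)/2},\qquad z_b=\sqrt{(g+D_0)/2},\qquad z_c=y_0 .
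\]

\begin{lemma}[Dark cells]\label{LEM:dark}
Suppose that $|z_k|,|z_c|\le B$ on $J$, and that $g$ is large in terms of $B$ and $\tau$. Then there is $y\in C^1(J)$, with $|y|=|z_c|$ and $y(0)=y_0$, such that the cell contributes $\s gy+O(g^{-1})$ to the right-hand side of \eqref{veq}, and
\begin{equation}\label{yeq}
i\dot y=\s g\,(v_k+\ld^{-1}y)-3\s|y|^2y+O(g^{-1}).
\end{equation}
The implicit constants depend only on $B$ and $\tau$.
\end{lemma}

\begin{proof}
With $Y$ as in \eqref{Y}, the equations for the three high nodes give
\begin{equation}\label{d1}
\begin{gathered}
i\dot z_a\cj{z_a}=\s(2Y-|z_a|^4),\qquad i\dot z_b\cj{z_b}=\s(2\cj Y-|z_b|^4),\\
i\dot z_c\cj{z_c}=\s(2Y-|z_c|^4).
\end{gathered}
\end{equation}
Taking imaginary parts, we get
\[
\tfrac d{dt}|z_a|^2=-\tfrac d{dt}|z_b|^2=\tfrac d{dt}|z_c|^2=4\s\im Y .
\]
Therefore $|z_a|^2+|z_b|^2=g$ and
\begin{equation}\label{d2}
D:=|z_b|^2-|z_a|^2=-\s\kappa-2|z_c|^2=O(1).
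\end{equation}
For large $g$, neither $z_a$ nor $z_b$ vanishes, and
\[
G:=2|z_a||z_b|=\sqrt{g^2-D^2}=g+O(g^{-1}).
\]
Write $2\cj{z_a}z_b=Ge^{i\varphi}$, with $\varphi$ continuous and $\varphi(0)=0$. Set
\[
\psi(t)=(\nu+Q(k)+\theta)t+\varphi(t),\qquad y=e^{-i\psi}z_c .
\]
Then the contribution of the cell to \eqref{veq} is exactly $\s Gy$. Moreover $2Y=Gv_k\cj y$, and the equation for $z_c$ becomes
\begin{equation}\label{d3}
i\dot y=\dot\psi\,y-\s|y|^2y+\s Gv_k .
\end{equation}
The real parts of \eqref{d1} give $\frac d{dt}\arg z_\ell=\s|z_\ell|^2-2\s|z_\ell|^{-2}\re Y$ for $\ell=a,b$. Hence
\[
\dot\varphi=\s D\Big(1+\frac{2\re Y}{|z_a|^2|z_b|^2}\Big)=\s D\Big(1+\frac{4\re(v_k\cj y)}G\Big)=\s D+O(g^{-1}).
\]
By \eqref{kappa} and \eqref{d2}, it follows that $\dot\psi=\s g/\ld-2\s|y|^2+O(g^{-1})$. Inserting this into \eqref{d3} yields \eqref{yeq}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:steer}]
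Enlarge $S$, allowing $w_k\equiv0$, so that it also contains the Fourier support of $\Nf(w(t))$ for all $t$. Set
\[
\ld=(2-\gamma)(|S|+1),\qquad B=1+(1+|\ld|)\|w\|_{C_T\A}.
\]
We first assume that $\gamma\ne2$, so that $\ld\ne0$. The construction involves a small $\delta>0$, a large integer $K$, and a large $g\in(\tau/|\ld|)\mathbb N$, chosen in this order.

\medskip
\noindent$\bullet$ {\bf Step 1:} The network.
For $k\in S$, define the smooth function
\begin{equation}\label{f}
f_k=(1+\ld^2)\,i\dot w_k-Q(k)w_k-\s\Nf(w)_k+3\s\ld^4|w_k|^2w_k .
\end{equation}
By the Stone-Weierstrass theorem, there are finitely many $\beta_{km}\in\C$ and $\omega_{km}\in\R$ such that
\begin{equation}\label{SW}
\sum_{k\in S}\ \sup_{|t|\le T}\Big|f_k(t)-\sum_m2\s\beta_{km}e^{-i(Q(k)+\omega_{km})t}\Big|\le\delta .
\end{equation}
We will arrange that $M=(|S|+1)g$. Thus
\[
\nu=\s\ld g\in\tau\Z .
\]
On the low nodes we take $z_k(0)=w_k(0)$. We attach the following cells.
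\begin{itemize}
\item[(a)] For each $(k,m)$, we attach $K$ sources at $k$, with $\theta=-\nu$ and with parameters $\alpha=K^{-1/3}$, $\beta_{km}$, $\omega_{km}$.
\item[(b)] For each $k\in S$, we attach one dark cell at $k$, with $y_0=-\ld w_k(0)$. We denote its node $c$ by $c_k$.
\item[(c)] We attach one more cell $(0,a,b,c;0)$, with $z_a(0)=\sqrt{g-M_0}$ and $z_b(0)=z_c(0)=0$.
\end{itemize}
Here $M_0$ is the total initial mass of the low nodes, the sources, and the nodes $c_k$. It does not depend on $g$, and we take $g\ge M_0$. The nodes $a,b$ of each dark cell carry mass $g$, so indeed $M=(|S|+1)g$.

In the cell (c), the equations for $z_b,z_c$ are satisfied by $z_b=z_c=0$. By uniqueness these amplitudes remain zero, and the cell contributes nothing to \eqref{veq}. Its only role is to adjust the mass.

\medskip
\noindent$\bullet$ {\bf Step 2:} The reduced equations.
Let $J\subset[-T,T]$ be the largest interval containing $0$ on which the solution exists, $\|v\|_\A\le B$, and $|z_{c_k}|\le B$ for all $k\in S$. Let $F_k$ be the total contribution of the sources to \eqref{veq}. Since $K\alpha^3=1$, Lemma \ref{LEM:source} and \eqref{SW} give, for large $K$,
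\begin{equation}\label{Ff}
\sum_{k\in S}|F_k-f_k|\le\delta+C_\delta K^{-1/3}\quad\text{on }J,
\end{equation}
where $C_\delta$ is independent of $K$ and $g$.

For $k\in S$, let $y_k$ be the function given by Lemma \ref{LEM:dark}, and put
\[
P_k=Q(k)v_k+\s\Nf(v)_k+F_k,\qquad R_k=-3\s|y_k|^2y_k .
\]
Since $\nu=\s\ld g$, we have on $J$
\begin{equation}\label{red}
\begin{aligned}
i\dot v_k&=\s g\,(\ld v_k+y_k)+P_k+O(g^{-1}),\\
i\dot y_k&=\s g\ld^{-1}(\ld v_k+y_k)+R_k+O(g^{-1}).
\end{aligned}
\end{equation}
The large terms vanish on the line $y_k=-\ld v_k$. To separate this direction, set
\[
\xi_k=\frac{v_k-\ld y_k}{1+\ld^2},\qquad \zeta_k=\frac{\ld v_k+y_k}{1+\ld^2}.
\]
Then $v_k=\xi_k+\ld\zeta_k$ and $y_k=\zeta_k-\ld\xi_k$. The system \eqref{red} becomes
\begin{align}
i\dot\xi_k&=\frac{P_k-\ld R_k}{1+\ld^2}+O(g^{-1}),&\xi_k(0)&=w_k(0),\label{slow}\\
i\dot\zeta_k&=\Omega\zeta_k+\frac{\ld P_k+R_k}{1+\ld^2}+O(g^{-1}),&\zeta_k(0)&=0,\label{fast}
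\end{align}
where $\Omega=\s g(\ld+\ld^{-1})$ is real and $|\Omega|\ge2g$. For $k\notin S$, we simply have
\begin{equation}\label{out}
i\dot v_k=(\nu+Q(k))v_k+\s\Nf(v)_k,\qquad v_k(0)=0 .
\end{equation}

\medskip
\noindent$\bullet$ {\bf Step 3:} The error estimate.
In this step, constants depend only on $w,S,T,\gamma,Q$. Define
\[
E(t)=\|v-w\|_\A+\sum_{k\in S}|y_k+\ld w_k| .
\]
This quantity is comparable to $\sum_{k\in S}(|\xi_k-w_k|+|\zeta_k|)+\sum_{k\notin S}|v_k|$.

Let $P_k^0,R_k^0$ be obtained from $P_k,R_k$ by replacing $(v,y_k,F_k)$ with $(w,-\ld w_k,f_k)$. They are smooth functions of $t$, independent of $\delta,K,g$. By \eqref{Ff}, we have on $J$
\begin{equation}\label{lip}
\sum_{k\in S}\big(|P_k-P_k^0|+|R_k-R_k^0|\big)\le CE+\delta+C_\delta K^{-1/3}.
\end{equation}
We now treat the three equations in turn.

Since $R_k^0=3\s\ld^3|w_k|^2w_k$, the definition \eqref{f} says that
\[
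i\dot w_k=\frac{P_k^0-\ld R_k^0}{1+\ld^2}.
\]
We subtract this from \eqref{slow} and integrate in time.

In \eqref{fast} we use Duhamel's formula. The part of the forcing that is not controlled by \eqref{lip} is removed by the fast rotation: an integration by parts gives
\[
\int_0^te^{-i\Omega(t-t')}\big(\ld P_k^0+R_k^0\big)(t')\,dt'=O(g^{-1}).
\]

In \eqref{out} we use Duhamel's formula again. Since $\Nf(w)_k=0$ for $k\notin S$, we have $\sum_{k\notin S}|\Nf(v)_k|\le CE$.

Adding the three estimates and applying Gronwall's inequality, we obtain
\begin{equation}\label{final}
\sup_{t\in J}E(t)\le C\big(\delta+C_\delta K^{-1/3}+g^{-1}\big).
\end{equation}
Choose $\delta$, then $K$, and then $g$, so that the right-hand side is at most $\eta$. Since $\eta\le\frac12$, we get $\|v\|_\A\le B-\frac12$ and $|z_{c_k}|=|y_k|\le B-\frac12$ on $J$. By Lemma \ref{LEM:net} and continuity, $J=[-T,T]$. This settles the case $\gamma\ne2$.

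\smallskip
If $\gamma=2$, then $\nu=\ld=0$ for every value of $M$, and we attach only the sources (a). Equation \eqref{slow} holds with $\xi_k=v_k$ and without the term $O(g^{-1})$. There are no variables $y_k,\zeta_k$. Step 3, with $E=\|v-w\|_\A$, gives \eqref{final} without $g^{-1}$, and we conclude in the same way.
\end{proof}

\section{Density of smooth solutions}\label{SEC:6}

\begin{proof}[Proof of Theorem \ref{THM:3}]
We may assume that $\eta\le1$. Let $z$ be given by Proposition \ref{PROP:steer} with $\eta/2$ in place of $\eta$, and put
\[
C_*=1+\sup_{|t|\le T}\sum_{h\in\HH}|z_h(t)| .
\]
The network and $z$ are now fixed, and we apply Proposition \ref{PROP:approx}. By \eqref{gauge}, the function $u=e^{-i\nu t}u_j$ is a smooth solution of \eqref{NLS1} on $[-T,T]$. By \eqref{v}, we have $u=w+u^{\rm hi}+u^{\rm err}$, where
\begin{align*}
u^{\rm hi}&=e^{-i\nu t}\sum_{h\in\HH}z_h(t)e^{i(n_h\cdot x-Q(n_h)t)},\\
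u^{\rm err}&=(v-w)+e^{-i\nu t}(u_j-u_j^\flat).
\end{align*}
Clearly $u^{\rm err}(0)=0$ and $\|u^{\rm hi}\|_{C_T\A}\le C_*$. For large $j$, we have $|n_h|\ge N$ for all $h\in\HH$, and $\|u_j-u_j^\flat\|_{C_T\A}\le\eta/2$. This gives (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}]
We prove the statement for \eqref{NLS1}. The paths considered in Theorem \ref{THM:3} are dense in $C_TH^s$, so we may assume that $w$ is one of them. Since $s<0$, the solution given by that theorem satisfies
\[
\|u-w\|_{C_TH^s}\le C_*N^s+\eta .
\]
Its datum $w(0)+u^{\rm hi}(0)$ is a trigonometric polynomial. As $C_*$ does not depend on $N$, we can take $\eta$ small and then $N$ large.
\end{proof}

\section{Regularizations of generic initial data}\label{SEC:7}

\begin{proof}[Proof of Theorem \ref{THM:2}]
Again we treat \eqref{NLS1}. Write $\Psi(\phi)$ for the maximal solution with datum $\phi\in\A$. For each $T\in\mathbb N$, fix a dense sequence $(h_{T,m})_{m\ge1}$ in the separable space $\{h\in C_TH^s:h(0)=0\}$. For $T,m,j\in\mathbb N$, let $\mathcal U_{T,m,j}$ be the set of $u_0\in H^s$ for which there is an integer $N\ge j$ such that $\Psi(\pi_Nu_0)$ exists on $[-T,T]$ and
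\[
\|\Psi(\pi_Nu_0)-u_0-h_{T,m}\|_{C_TH^s}<1/j .
\]

This set is open, by the local theory in $\A$ and the boundedness of $\pi_N:H^s\to\A$.

To see that it is dense, let $\psi\in H^s$ and $0<\eps<1/(2j)$. By Theorem \ref{THM:1}, there is a trigonometric polynomial $\phi$ such that $\Psi(\phi)$ exists on $[-T,T]$ and
\[
\|\Psi(\phi)-\psi-h_{T,m}\|_{C_TH^s}<\eps .
\]
At $t=0$ this gives $\|\phi-\psi\|_{H^s}<\eps$. Hence
\[
\|\Psi(\phi)-\phi-h_{T,m}\|_{C_TH^s}<2\eps<1/j .
\]
Since $\pi_N\phi\to\phi$ in $\A$, we have $\Psi(\pi_N\phi)\to\Psi(\phi)$ in $C_T\A$. Therefore $\phi\in\mathcal U_{T,m,j}$, which proves density.

By Baire's theorem, $\mathcal G=\bigcap_{T,m,j}\mathcal U_{T,m,j}$ is a dense $G_\delta$ set. Let $u_0\in\mathcal G$, and let $w$ be a path with $w(0)=u_0$. Extending $w$ continuously, we may assume that $T\in\mathbb N$. Choose $m_j$ such that $h_{T,m_j}\to w-u_0$ in $C_TH^s$. Let $N_j\ge j$ be given by the fact that $u_0\in\mathcal U_{T,m_j,j}$. The data $\pi_{N_j}u_0$ are smooth, so the solutions $\Psi(\pi_{N_j}u_0)$ are smooth on $[-T,T]$, and they converge to $w$ in $C_TH^s$.
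\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} E.~Arimondo, \emph{Coherent population trapping in laser spectroscopy}, Progress in Optics 35 (1996), 257--354.

\bibitem{BO93} J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{BO96} J.~Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996), 421--445.

\bibitem{BD} J.~Bourgain, C.~Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{CG} N.~Camps, L.~Gassot, \emph{Pathological set of initial data for scaling-supercritical nonlinear Schr\"odinger equations}, Int. Math. Res. Not. (2023).

\bibitem{CDS} R.~Carles, E.~Dumas, C.~Sparber, \emph{Multiphase weakly nonlinear geometric optics for Schr\"odinger equations}, SIAM J. Math. Anal. 42 (2010), 489--518.

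\bibitem{CK} R.~Carles, T.~Kappeler, \emph{Norm-inflation with infinite loss of regularity for periodic NLS equations in negative Sobolev spaces}, Bull. Soc. Math. France 145 (2017), 623--642.

\bibitem{Ch} M.~Christ, \emph{Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{CCT} M.~Christ, J.~Colliander, T.~Tao, \emph{Instability of the periodic nonlinear Schr\"odinger equation}, arXiv:math/0311227.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{WN} \emph{Cubic NLS on the circle with white-noise initial data: a strong solution}, preprint (2026), arXiv:2612.12903.

\bibitem{DNY} Y.~Deng, A.~Nahmod, H.~Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022), 539--686.

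\bibitem{GO} Z.~Guo, T.~Oh, \emph{Non-existence of solutions for the periodic cubic NLS below $L^2$}, Int. Math. Res. Not. (2018), no.~6, 1656--1729.

\bibitem{Ki} N.~Kishimoto, \emph{A remark on norm inflation for nonlinear Schr\"odinger equations}, Commun. Pure Appl. Anal. 18 (2019), 1375--1402.

\bibitem{Mo} L.~Molinet, \emph{On ill-posedness for the one-dimensional periodic cubic Schr\"odinger equation}, Math. Res. Lett. 16 (2009), 111--120.

\bibitem{Oh} T.~Oh, \emph{A remark on norm inflation with general initial data for the cubic nonlinear Schr\"odinger equations in negative Sobolev spaces}, Funkcial. Ekvac. 60 (2017), 259--277.

\bibitem{Sa} A.~Sarychev, \emph{Controllability of the cubic Schroedinger equation via a low-dimensional source term}, Math. Control Relat. Fields 2 (2012), 247--270.

\bibitem{SW} S.~Shen, Y.~Wang, \emph{Norm inflation for the cubic hyperbolic NLS on $\T^2$}, preprint (2026), arXiv:2606.19309.

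\bibitem{ST} C.~Sun, N.~Tzvetkov, \emph{Concerning the pathological set in the context of probabilistic well-posedness}, C. R. Math. Acad. Sci. Paris 358 (2020), 989--999.

\end{thebibliography}

\end{document}
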